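\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\dd}{\mathrm d}
\newcommand{\res}{\operatorname{res}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title[Closed geodesics of given length and homology]{Closed geodesics of given length and homology,\\ and traces of the commutator subgroup of $\Gamma(2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a torsion-free congruence subgroup of the modular group. For almost every integer $t$ we will establish a local limit theorem for the homology classes of the closed geodesics on $\Gamma\backslash\HH$ of trace exactly $t$. As an application, let $h'(t)$ and $h^\star(t)$ count the conjugacy classes of trace $t$ in the thin group $[\Gamma(2),\Gamma(2)]$ and in its congruence closure. Then for almost all admissible $t$ we have
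$$
h'(t)\sim \frac{72\,h^\star(t)}{(\log |t|)^2}.
$$
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma\subset PSL(2,\Z)$ be a torsion-free congruence subgroup, and suppose that $M=\Gamma\backslash\HH$ has genus $g$ and $r$ cusps. Put $\kappa=g+r-1$. A hyperbolic conjugacy class of trace $\pm t$, $t\geq 3$, gives an oriented closed geodesic of length $L_t=2\log\frac{t+\sqrt{t^2-4}}{2}$. For $\beta\in H_1(M,\Z)$ let $\pi(t,\beta)$ be the number of primitive such geodesics with homology class $\beta$. Epstein \cite{Ep} proved that for fixed $\beta$
\begin{align}\label{epstein}
\sum_{t\leq x}\pi(t,\beta)\sim c_\Gamma\,\frac{x^2}{(\log x)^{\kappa+1}},\qquad c_\Gamma>0 .
\end{align}
For compact surfaces the corresponding result is due to Phillips and Sarnak \cite{PS} and to Katsuda and Sunada \cite{KS}. Since $\Gamma$ is arithmetic, a single length is typically shared by about $t/\log t$ geodesics, and one may ask for an asymptotic formula for the individual terms in \eqref{epstein}. We will obtain such a formula for almost all $t$.

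The main term has two factors. The first is arithmetic. Call a character \emph{congruence} if it is trivial on some congruence subgroup. The congruence characters of $\Gamma$ form a finite group $\mathcal C$. Let $\pi^\star(t,\beta)$ be the number of primitive geodesics $\gamma$ of length $L_t$ with $\psi(\gamma)=\psi(\beta)$ for all $\psi\in\mathcal C$. This counts classes of binary quadratic forms under congruence conditions, and its mean order is $t/\log t$.

The second factor is analytic. For $\omega\in H^1(M,\R)$ let $\res_{\mathfrak a}\omega$ be the period of $\omega$ around the cusp $\mathfrak a$. The classes with no such periods are represented by square integrable harmonic forms, and make up a space of dimension $2g$. Fix a complement to this space, and accordingly write $\omega=\omega_C+\omega_E$ with $\omega_C$ harmonic and square integrable. We set
$$
q(\omega)=\frac{1}{\vol M}\Bigl(2\pi\sum_{\mathfrak a}|\res_{\mathfrak a}\omega|+4\pi^2\|\omega_C\|^2\Bigr),\qquad
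\Phi_L(\beta)=\int_{H^1(M,\R)}e^{-Lq(\omega)}e(-\langle\omega,\beta\rangle)\,\dd\omega,
$$
where $e(z)=e^{2\pi iz}$ and $H^1(M,\Z)$ has covolume one. By homogeneity $\Phi_L(0)=\Phi_1(0)L^{-\kappa}$, and $\Phi_L(\beta)\sim\Phi_L(0)$ for fixed $\beta$.

\begin{theorem}\label{thm1}
Let $\Gamma$ be a torsion-free congruence subgroup of $PSL(2,\Z)$. As $t\to\infty$ through a set of integers of natural density one, we have
$$
\pi(t,\beta)=|\mathcal C|\,\pi^\star(t,\beta)\,\Phi_{2\log t}(\beta)+o\left(\frac{t}{(\log t)^{\kappa+1}}\right)
$$
uniformly in $\beta\in H_1(M,\Z)$.
\end{theorem}

The case $\beta=0$ concerns the traces of the commutator subgroup of $\Gamma$, which is a thin group. Consider in particular the commutator subgroup $\Gamma(2)'$ of $\Gamma(2)\subset SL(2,\Z)$. An integer is called admissible if it is a trace of $\Gamma(2)'$ modulo every positive integer. Ogrodnik \cite{Og} showed that $t$ is admissible if and only if
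$$
t\equiv 2,18,66,146\bmod 256\qquad\text{and}\qquad t\equiv 0,2,3,6,7\bmod 9 .
$$
Let $h'(t)$ and $h^\star(t)$ be the numbers of $SL(2,\Z)$-conjugacy classes of trace $t$ contained in $\Gamma(2)'$ and in its congruence closure respectively.

\begin{theorem}\label{thm2}
As $|t|\to\infty$ through the admissible integers outside a set of density zero, we have $h^\star(t)>0$ and
$$
h'(t)\sim\frac{72\,h^\star(t)}{(\log|t|)^2}.
$$
In particular almost every admissible integer is a trace of $\Gamma(2)'$.
\end{theorem}

The local-global problem for traces of thin groups and semigroups was formulated by Bourgain and Kontorovich \cite{BK}, who obtained a level of distribution for such traces. Kontorovich and Zhang \cite{KZ} proved a density one theorem for thin groups containing a parabolic element. The group $\Gamma(2)'$ has no parabolic elements. It is conjectured in \cite{Og} that its traces include all large admissible integers. It is also shown there that at least $x^{1-o(1)}$ integers up to $x$ occur, while the existence of a positive proportion is left open.

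We do not detect the value of the trace by harmonic analysis. Instead we use the fact that a prime which splits in $\mathbb Q(\sqrt{t^2-4})$ permutes the geodesics of length $L_t$. This is the symmetry behind Linnik's ergodic method (see \cite{Li}, \cite{ELMV}). Averaging over it and applying Cauchy's inequality, we arrive at sums over geodesics of \emph{all} lengths on auxiliary covers of level $n$, twisted by characters. These can be estimated by the trace formula. Since we have to save more than $(\log x)^\kappa$, the level must grow with $x$, and so we need a spectral gap for the twisted Laplacian which is independent of $n$. We obtain it by lowering the level from $n$ to the square of a fixed prime. This step is a form of the Mautner phenomenon \cite{Ma}. The characters for which there is no gap are then treated by a symbol calculation of the kind introduced by Mennicke \cite{Me} for the congruence subgroup problem (see also Serre \cite{Se}).

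\begin{remark}
Our argument gives no rate of convergence, and it does not prove that \emph{every} large admissible integer is a trace of $\Gamma(2)'$.
\end{remark}

\begin{remark}
A random walk model in \cite{Og} leads to the conjecture $h'(t)\asymp h(t)/\log|t|$, where $h(t)\geq h^\star(t)$ counts the classes congruent to $I$ or $5I$ modulo $8$. On average this is already incompatible with \eqref{epstein}. Theorem~\ref{thm2} shows that it fails for almost every admissible $t$, and gives the correct formula.
\end{remark}

\section{The set up}

\subsection{Characters to detect the homology class}
Until Section~\ref{sec-comm} all groups are viewed in $PSL(2,\Z)$, and all characters are unitary. For $\omega\in H^1(M,\R)$ put $\chi_\omega(\gamma)=e(\langle\omega,\gamma\rangle)$. This identifies the character group of $\Gamma$ with the torus $\T=H^1(M,\R)/H^1(M,\Z)$. We fix a multiple $N$ of $6$ such that $\Gamma(N)\subset\Gamma$ and every $\psi\in\mathcal C$ is trivial on $\Gamma(N)$.

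Call $t\geq 3$ \emph{simple} if it is not the trace of a proper power in $SL(2,\Z)$. Only $O(\sqrt x)$ integers up to $x$ fail to be simple. For simple $t$ let $\mathcal G_t$ be the set of conjugacy classes of $\Gamma$ of trace $\pm t$. These are all primitive, and we have
\begin{align}\label{fourier}
\pi(t,\beta)=\int_\T A(t,\chi)\bar\chi(\beta)\,\dd\chi,\qquad\text{where}\quad A(t,\chi)=\sum_{\gamma\in\mathcal G_t}\chi(\gamma).
\end{align}
Similarly
\begin{align}\label{fourier2}
|\mathcal C|\,\pi^\star(t,\beta)=\sum_{\psi\in\mathcal C}A(t,\psi)\bar\psi(\beta).
\end{align}

\subsection{The action of split primes}
The letter $\ell$ will always denote a prime with $\ell\equiv 1\bmod N^2$. We say that $\ell$ is \emph{split} for $t$ if $t^2-4$ is a non-zero square modulo $\ell$. For a finite set $S$ of such primes $\ell$, let $Q$ be their product, and let $\mathcal T_S$ be the set of simple $t$ for which every $\ell\in S$ is split.

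Let $t\in\mathcal T_S$ and $R=\Z[X]/(X^2-tX+1)$. For $\ell\in S$ we have $\ell R=\mathfrak p_\ell\bar{\mathfrak p}_\ell$. Represent a class in $\mathcal G_t$ by a matrix $\gamma$ of trace $t$, so that $\Z^2$ becomes an $R$-module. Let $\mathfrak n$ be a product of ideals $\mathfrak p_\ell$, $\bar{\mathfrak p}_\ell$, of norm $n$. As $n\equiv 1\bmod N$, we can write
$$
\mathfrak n\Z^2=\alpha\Z^2\qquad\text{with}\quad\det\alpha=n,\quad\alpha\equiv I\bmod N,
$$
and $\alpha$ is unique up to right multiplication by $\Gamma(N)$. The matrix $\alpha^{-1}\gamma\alpha$ is integral, has trace $t$, and is congruent to $\gamma$ modulo $N$. So it defines a class $\mathfrak n\cdot\gamma\in\mathcal G_t$, which depends only on the class of $\gamma$. From the definition $\mathfrak m\cdot(\mathfrak n\cdot\gamma)=\mathfrak{mn}\cdot\gamma$, and $\ell R$ acts trivially. Hence the ideals $\mathfrak p_\ell$ act by commuting permutations $\tau_\ell$ of $\mathcal G_t$, and these preserve every $\psi\in\mathcal C$. For $\mathbf e\in\Z^S$ we write $\tau^{\mathbf e}=\prod\tau_\ell^{e_\ell}$.

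Now let $n=\prod_{\ell\in S}\ell^{e_\ell}$ with $e_\ell\geq0$. We put
$$
a_n=\sm n001,\qquad\Gamma_n=\Gamma\cap\Gamma_0(n),\qquad\delta_n\chi(\gamma)=\chi(a_n\gamma a_n^{-1})\bar\chi(\gamma).
$$
Then $\delta_n\chi$ is a character of $\Gamma_n$. The eigenvalues of $\gamma\in\mathcal G_t$ lie in $\Z_\ell$ and are distinct modulo $\ell$. Therefore the $\gamma$-stable sublattices of $\Z^2$ with cyclic quotient of order $n$ are exactly the $\mathfrak n\Z^2$, where $\mathfrak n$ is formed by choosing one of $\mathfrak p_\ell^{e_\ell}$, $\bar{\mathfrak p}_\ell^{e_\ell}$ for each $\ell\mid n$. The group $\Gamma$ is transitive on the sublattices with cyclic quotient of order $n$, and the stabilizer of $\Z\oplus n\Z$ is $\Gamma_n$. Also the centralizer of $\gamma$ is generated by $\gamma$. So pairs consisting of a class in $\mathcal G_t$ and such a stable sublattice correspond bijectively to the conjugacy classes of $\Gamma_n$ of trace $\pm t$. Denoting the set of the latter by $\mathcal G_t(n)$, we get
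\begin{align}\label{hecke}
\sum_{\substack{\mathbf e'\in\Z^S\\|e'_\ell|=e_\ell}}\;\sum_{\gamma\in\mathcal G_t}\chi(\tau^{\mathbf e'}\gamma)\bar\chi(\gamma)=\sum_{\gamma\in\mathcal G_t(n)}\delta_n\chi(\gamma).
\end{align}

\subsection{Application of Cauchy's inequality}
Let $x$ be large. Fix a smooth function $K\geq 0$, supported in $[1,2]$ and not identically zero. We set $k(u)=K(u/x^2)$ and
$$
w(t)=\frac{2L_t}{\sqrt{t^2-4}}\int_v^\infty\frac{k(u)}{\sqrt{u-v}}\,\dd u,\qquad v=\frac{t^2-4}{4}.
$$
This weight is non-negative, vanishes for $t>3x$, and satisfies
\begin{align}\label{wlow}
w(t)\gg\log x\qquad\text{for}\quad 3\leq t\leq x.
\end{align}
For a character $\xi$ of $\Gamma_n$ put
$$
\mathcal O_n(\xi)=\sum_{t\in\mathcal T_S}w(t)\sum_{\gamma\in\mathcal G_t(n)}\xi(\gamma),\qquad\mathcal D=\mathcal O_1(1).
$$

Let $E$ be a positive integer, and let $X_\chi(\gamma)$ be the mean of $\chi(\tau^{\mathbf e}\gamma)$ over the $\mathbf e$ with $0\leq e_\ell<E$. For $\psi\in\mathcal C$ and real $\rho$ we have
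$$
A(t,\psi\chi)-\rho A(t,\psi)=\sum_{\gamma\in\mathcal G_t}\psi(\gamma)\bigl(X_\chi(\gamma)-\rho\bigr).
$$
We take absolute values, sum over $t$ and apply Cauchy's inequality. On opening $|X_\chi|^2$ and using \eqref{hecke}, we find that
\begin{align}\label{V}
\mathcal V(\chi):=\sum_{t\in\mathcal T_S}w(t)\sum_{\gamma\in\mathcal G_t}|X_\chi(\gamma)|^2=\sum_{n\mid Q^{E-1}}c_n\,\mathcal O_n(\delta_n\chi),
\end{align}
where $c_n=\prod_{\ell\in S}(E-e_\ell)E^{-2}$. Note that $\sum c_n\leq 1$. The case $\chi=1$ gives
\begin{align}\label{mass}
\sum_{n\mid Q^{E-1}}c_n\,\mathcal O_n(1)=\mathcal D.
\end{align}

\begin{lemma}\label{lem-cauchy}
For $\chi\in\T$, $\psi\in\mathcal C$ and $\rho\in\R$ we have
$$
\sum_{t\in\mathcal T_S}w(t)\,|A(t,\psi\chi)-\rho A(t,\psi)|\leq\mathcal D^{1/2}\Bigl(\mathcal V(\chi)-2\rho\operatorname{Re}\mathcal O_1(\chi)+\rho^2\mathcal D\Bigr)^{1/2}.
$$
\end{lemma}

The diagonal $n=1$ contributes $E^{-|S|}\mathcal D$ to \eqref{V}. The off-diagonal terms $n>1$ are governed by the bottom of the spectrum of the Laplacian twisted by $\delta_n\chi$.

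\section{The bottom of the spectrum}

\subsection{At most one small eigenvalue}
Let $\xi$ be a character of a torsion-free congruence group $G$. Let $\lambda_0(G,\xi)$ be the bottom of the spectrum of the non-negative Laplacian $\Delta$ on functions satisfying $\varphi(\gamma z)=\xi(\gamma)\varphi(z)$ for $\gamma\in G$. We write $\mathbb E$ for the mean value over $G\backslash\HH$. By Selberg's theorem \cite{Sel}, the untwisted spectrum orthogonal to the constants lies in $[3/16,\infty)$.

Suppose $\mathbb E|\varphi|^2=1$ and $\mathbb E|\nabla\varphi|^2\leq\lambda$. The function $|\varphi|$ is $G$-invariant and $|\nabla|\varphi||\leq|\nabla\varphi|$. So its variance is at most $6\lambda$, and it follows that
\begin{align}\label{flat}
\mathbb E(|\varphi|-1)^2\leq12\lambda,\qquad\mathbb E\bigl||\varphi|^2-1\bigr|\ll\sqrt\lambda .
\end{align}
Suppose now that the spectral subspace for $[0,\lambda)$ contains orthonormal $\varphi_1$, $\varphi_2$. Applying \eqref{flat} to the four functions $(\varphi_1+i^j\varphi_2)/\sqrt2$ and polarizing, we get $\mathbb E|\varphi_1\varphi_2|\ll\sqrt\lambda$. Applying it to $\varphi_1$ and $\varphi_2$, we get $\mathbb E|\varphi_1\varphi_2|=1+O(\sqrt\lambda)$. These are contradictory for small $\lambda$.

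\begin{lemma}\label{lem-simple}
There is an absolute constant $0<\lambda^\star\leq 3/16$ such that, for all $G$ and $\xi$, the spectrum in $[0,\lambda^\star)$ is empty or consists of one simple eigenvalue.
\end{lemma}

\subsection{Products of characters}
We define
$$
\Lambda(\xi)=\min\Bigl\{\lambda^\star,\ \inf_{G'}\lambda_0(G',\xi)\Bigr\},
$$
where $G'$ runs over the congruence subgroups of $G$. An eigenfunction for a group is also one for its subgroups of finite index. So Lemma~\ref{lem-simple} shows that
\begin{align}\label{attained}
\lambda_0(G',\xi)<\lambda^\star\quad\Longrightarrow\quad\lambda_0(G',\xi)=\Lambda(\xi).
\end{align}
In particular $\Lambda(\xi)=0$ if and only if $\xi$ is congruence. The number $\Lambda(\xi)$ is unchanged by restriction to a congruence subgroup, by multiplication by a congruence character, and by complex conjugation. It is also unchanged if we replace $\xi$ by $\xi^\alpha(\gamma)=\xi(\alpha\gamma\alpha^{-1})$ with $\alpha\in GL^+(2,\mathbb Q)$. Indeed $\alpha$ is an isometry of $\HH$, and a rational conjugate of a congruence group contains a congruence group.

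Suppose $\Lambda(\xi_1)$ and $\Lambda(\xi_2)$ are sufficiently small, and let $\varphi_1$, $\varphi_2$ be the corresponding normalized eigenfunctions on a common congruence subgroup. Put $f_j=\varphi_j/\max(1,|\varphi_j|)$. Then $f_j$ transforms by $\xi_j$, and we have $|f_j|\leq1$ and $|\nabla f_j|\leq|\nabla\varphi_j|$. Using \eqref{flat} we get
$$
\mathbb E|f_1f_2|^2\geq\tfrac12,\qquad\mathbb E|\nabla(f_1f_2)|^2\leq2\Lambda(\xi_1)+2\Lambda(\xi_2).
$$
This proves the next lemma when its right hand side is small. In the other case it is trivial.

\begin{lemma}\label{lem-product}
We have $\Lambda(\xi_1\xi_2)\ll\Lambda(\xi_1)+\Lambda(\xi_2)$, with an absolute implied constant.
\end{lemma}

\subsection{Characters close to the identity}
Next we compute $\lambda_0(\Gamma,\chi_\omega)$ as $\omega\to0$. An expansion of this type is the basis of \cite{Ep}, and we give a short variational proof. In each cusp take the coordinate $z=\theta+iy$ with $\theta\in\R/\Z$ and $y\geq1$, and write $p_{\mathfrak a}=\res_{\mathfrak a}\omega$. We represent $\omega_E$, linearly in the class, by a closed form which equals $p_{\mathfrak a}\dd\theta$ in each cusp. The form $\omega_C$ decays exponentially there. Writing $\varphi=e(\int^z\omega)f$, we have to minimize
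$$
\mathcal E(f)=\int_M|\dd f+2\pi if\omega|^2
$$
over the functions $f$ on $M$ with given $L^2$ norm.

For the upper bound take $f=\exp(-2\pi|p_{\mathfrak a}|(y-1))$ in the cusps and $f=1$ elsewhere. Then $\int_M|f|^2\to\vol M$, and
$$
\mathcal E(f)\leq2\pi\sum_{\mathfrak a}|p_{\mathfrak a}|+4\pi^2\|\omega_C\|^2+O\bigl(q(\omega)^{3/2}\bigr).
$$
So for small $\omega$ there is an eigenvalue below $\lambda^\star$, and it is at most $(1+o(1))q(\omega)$.

For the lower bound let $f$ be the minimizer, with $\mathbb E|f|^2=1$. Fix $Y$ large, and let $M_Y$ be the surface with the cusps cut off at height $Y$. On $M_Y$ we have $|\omega|\ll_Y q(\omega)^{1/2}$, and hence $\dd f\to0$ in $L^2(M_Y)$. By Poincar\'e's inequality and \eqref{flat}, we may multiply $f$ by a constant of modulus one so that $f\to1$ in the Sobolev space $H^1(M_Y)$. Therefore
$$
\dd f+2\pi if\omega=\dd f+2\pi i\omega_C+o\bigl(q(\omega)^{1/2}\bigr)\qquad\text{in }L^2(M_Y).
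$$
The form $*\omega_C$ is closed, and in each cusp it has an exponentially decaying primitive. Cutting off these primitives we get a closed form $\sigma$, supported in the interior of $M_Y$, with $\|\sigma-{*\omega_C}\|\leq\varepsilon_Y\|\omega_C\|$, where $\varepsilon_Y\to0$ as $Y\to\infty$. Since $\int\dd f\wedge\sigma=0$, pairing with $\sigma$ gives
$$
\|\dd f+2\pi i\omega_C\|_{L^2(M_Y)}\geq2\pi\,\frac{1-\varepsilon_Y}{1+\varepsilon_Y}\,\|\omega_C\|.
$$
In the cusp $\mathfrak a$ put $b(y)^2=\int_0^1|f|^2\dd\theta$. The holonomy around each horocycle is $e(p_{\mathfrak a})$, and $|p_{\mathfrak a}|\leq1/2$. So the region $y\geq Y$ contributes to $\mathcal E(f)$ at least
$$
\int_Y^\infty\bigl(b'(y)^2+4\pi^2p_{\mathfrak a}^2b(y)^2\bigr)\dd y\geq2\pi|p_{\mathfrak a}|\,b(Y)^2 .
$$
The convergence in $H^1(M_Y)$ gives $b(Y)\to1$. We add these contributions, and let first $\omega\to0$ and then $Y\to\infty$.

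\begin{lemma}\label{lem-q}
As $\omega\to0$ we have $\Lambda(\chi_\omega)=\lambda_0(\Gamma,\chi_\omega)=(1+o(1))q(\omega)$.
\end{lemma}

\section{The off-diagonal}

\subsection{The Selberg transform}
We regard $k$ as a point-pair invariant, with $u=\sinh^2(\mathrm{dist}/2)$ (see \cite[Chapter 1]{Iw}). It acts on eigenfunctions of eigenvalue $\lambda=s(1-s)$ by the scalar
$$
\hat k(\lambda)=4\pi\int_0^\infty k(u)\phi_s(u)\,\dd u,\qquad\phi_s(u)=\frac1\pi\int_0^\pi\Bigl(1+2u+2\sqrt{u^2+u}\,\cos\theta\Bigr)^{s-1}\dd\theta .
$$
Put $H(\lambda)=\hat k(\lambda)/\hat k(0)$, and note that $\hat k(0)\asymp x^2$. Write $\lambda^\star=s^\star(1-s^\star)$ with $3/4\leq s^\star<1$. For $s^\star\leq s\leq1$ and $u\geq1$, the ratio $\phi_s(u)/u^{s-1}$ is bounded, and it tends to $1$ uniformly as $s\to1$. Also $\phi_s$ increases with $s\in[1/2,1]$. Hence $H$ is positive and decreasing on $[0,\lambda^\star]$, and in this range
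\begin{align}\label{H}
H(\lambda)\ll x^{-2\lambda},\qquad\text{and}\qquad H(\lambda)=x^{-2\lambda}+o(1)\quad\text{if }\lambda\ll1/\log x .
\end{align}
For $\lambda\geq\lambda^\star$ we have $|\phi_s|\leq\phi_{s^\star}$. The function $(1+\Delta)^2k$ is bounded and supported where $u\asymp x^2$. It follows that
\begin{align}\label{tail}
\hat k(\lambda)\ll x^{2s^\star}(1+\lambda)^{-2}\qquad\text{for }\lambda\geq\lambda^\star .
\end{align}

\subsection{The geometric side}
In the rest of this section implied constants may depend on $\Gamma$ and $S$, but not on $n$ or $\xi$. Let $F(\gamma)=1$ if every $\ell\in S$ is split for the trace of $\gamma$, and $F(\gamma)=0$ otherwise. Let $Y=x^{1-s^\star}$, and let $\Omega\subset\HH$ be the union of the $PSL(2,\Z)$-translates of the part $y\leq Y$ of the standard fundamental domain. Consider
$$
I(\xi)=\int_{\Gamma_n\backslash\Omega}\;\sum_{\gamma\in\Gamma_n}\xi(\gamma)F(\gamma)k(z,\gamma z)\,\dd\mu(z).
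$$
If we integrate over all of $\Gamma_n\backslash\HH$, then a primitive hyperbolic class of trace $\pm t$ contributes $\xi(\gamma)F(\gamma)w(t)$ (see \cite[\S10.5]{Iw}). For an imprimitive class the factor $L_t$ in $w(t)$ is replaced by the primitive length. So $I(\xi)$ differs from $\mathcal O_n(\xi)$ in three ways. We bound each of these in absolute value for $PSL(2,\Z)$, and multiply by the index of $\Gamma_n$, which is $O(n)$.

First, there are $O(\sqrt x)$ traces which are not simple. By the class number formula each of them contributes $O(x^{1+\varepsilon})$. Next let $z$ be a point of height $y$ in the standard fundamental domain. If $\gamma=\sm abcd$ and $k(z,\gamma z)\neq0$, then $|a|+|d|+|c|y\ll x$, and $|b|\ll xy$ when $c=0$. Each $c\neq0$ occurs for $O(x^2/|c|)$ matrices. So the hyperbolic terms outside $\Omega$ contribute $O(x^2Y^{-1}\log x)$. Finally, in a matrix of trace $2$ we have $bc=-(a-1)^2$. So for $y\leq Y$ there are $O(x^{1+\varepsilon}Y)$ non-hyperbolic terms. Consequently
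$$
I(\xi)=\mathcal O_n(\xi)+O\bigl(nx^{1+s^\star+\varepsilon}\bigr).
$$

\subsection{The spectral side}
Let $G=\Gamma_n\cap\Gamma(Q)$. This is a normal subgroup of bounded index in $\Gamma_n$, and $F$ is constant on its cosets. The integrand in $I(\xi)$ equals
$$
\sum_{\sigma\in G\backslash\Gamma_n}\xi(\sigma)F(\sigma)\,\mathcal K(z,\sigma z),\qquad\mathcal K(z,z')=\sum_{\gamma\in G}\xi(\gamma)k(z,\gamma z').
$$
Here $\mathcal K$ is the kernel of $\hat k(\Delta)$ on $L^2(G\backslash\HH,\xi)$. A unit disc centred in $\Omega$ covers each point of $G\backslash\HH$ at most $O(Y)$ times. So Sobolev's inequality gives $|\varphi(z)|\ll Y^{1/2}\|(1+\Delta)\varphi\|$ for $z\in\Omega$. We use this in both variables, together with \eqref{tail}. It shows that the spectrum in $[\lambda^\star,\infty)$ contributes $O(x^{2s^\star}Y)$ to $\mathcal K$ on $\Omega\times\Omega$, and hence $O(nx^{1+s^\star})$ to $I(\xi)$.

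By Lemma~\ref{lem-simple} and \eqref{attained}, there remains at most one eigenfunction $\varphi$ of norm one, and its eigenvalue is $\Lambda(\xi)$. As this eigenvalue is simple, we have $\varphi(\sigma z)=\xi(\sigma)\nu(\sigma)\varphi(z)$ for some character $\nu$ of $\Gamma_n/G$. The contribution of $\varphi$ to $I(\xi)$ is therefore
$$
\hat k(\Lambda(\xi))\;\frac{1}{[\Gamma_n:G]}\sum_{\sigma\in G\backslash\Gamma_n}F(\sigma)\bar\nu(\sigma)\;\int_{G\backslash\Omega}|\varphi|^2\dd\mu .
$$
In absolute value this is at most $\hat k(\Lambda(\xi))\bar F$, where $\bar F$ is the mean of $F$. For $\xi=1$ it equals $\hat k(0)\bar F(1+O(1/Y))$. If $n=1$ and $\xi=\chi_\omega$ with $\omega\to0$, then $\varphi$ comes from $M$. So $\nu=1$, and the last integral tends to $1$ by \eqref{flat}.

\begin{lemma}\label{lem-off}
There is an absolute constant $c_0>0$ such that
$$
|\mathcal O_n(\xi)|\leq H(\Lambda(\xi))\,\mathcal O_n(1)+O(nx^{2-c_0}).
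$$
If $x\to\infty$ and $q(\omega)\ll1/\log x$, then $\mathcal O_1(\chi_\omega)=x^{-2q(\omega)}\mathcal D+o(x^2)$.
\end{lemma}

Comparing with the case where $S$ is empty, we also see that $\mathcal D\ll x^2$ with a constant independent of $S$. We insert the lemma in \eqref{V} and use \eqref{mass}.

\begin{corollary}\label{cor-V}
We have
$$
\mathcal V(\chi)\leq\mathcal D\Bigl(E^{-|S|}+\max_{1<n\mid Q^{E-1}}H\bigl(\Lambda(\delta_n\chi)\bigr)\Bigr)+O(Q^Ex^{2-c_0}).
$$
\end{corollary}

\section{A spectral gap independent of the level}

\subsection{Lowering the level}
Fix $\chi\in\T$, and for $\alpha\in GL^+(2,\mathbb Q)$ put $d(\alpha)=\Lambda(\chi^\alpha\bar\chi)$. Thus $d(a_n)=\Lambda(\delta_n\chi)$. The function $d$ is unchanged on multiplying $\alpha$ by a scalar, and it vanishes on $\Gamma(N)$. By Lemma~\ref{lem-product} and the invariance of $\Lambda$, we have
$$
d(\alpha^{-1})=d(\alpha),\qquad d(\alpha\alpha')\ll d(\alpha)+d(\alpha').
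$$
Write $u(b)=\sm 1b01$ and $\bar u(c)=\sm 10c1$. Let $\ell\mid n$, and put $N'=(\ell-1)/N$, which is a multiple of $N$. Then
$$
u(N/\ell)=a_n^{-1}\,u(Nn/\ell)\,a_n,\qquad\bar u(N'/\ell)=a_n\,\bar u(N'n/\ell)\,a_n^{-1}.
$$
The middle factors lie in $\Gamma(N)$. So $d$ is $O(d(a_n))$ at both $u(N/\ell)$ and $\bar u(N'/\ell)$. On the other hand
$$
u(N/\ell)\begin{pmatrix}\ell^{-1}&0\\0&\ell\end{pmatrix}\bar u(N'/\ell)=\begin{pmatrix}1&N\\N'&\ell\end{pmatrix}\in\Gamma(N),
$$
and the diagonal matrix here is a scalar multiple of $a_{\ell^2}^{-1}$. Hence $d(a_{\ell^2})\ll d(a_n)$.

\begin{lemma}\label{lem-lower}
If $\ell\mid n$, then $\Lambda(\delta_n\chi)\gg\Lambda(\delta_{\ell^2}\chi)$, with an absolute implied constant.
\end{lemma}

\subsection{The gap near the identity}
Let $n>1$ be a fixed power of $\ell$. The maps $z\mapsto z$ and $z\mapsto nz$ induce coverings $\pi_1,\pi_2:\Gamma_n\backslash\HH\to M$, both of degree $n(1+1/\ell)$. The character $\delta_n\chi_\omega$ corresponds to the class $\omega'=\pi_2^*\omega-\pi_1^*\omega$. We will apply Lemma~\ref{lem-q} to the group $\Gamma_n$.

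Represent a cusp $\mathfrak a$ of $M$ by a reduced fraction $a/c$ with $\ell\nmid ac$. Its stabilizer in $\Gamma$ is generated by
$$
P(a,c)=I+j\begin{pmatrix}-ac&a^2\\-c^2&ac\end{pmatrix}
$$
for some $j\mid N$. Since $n\equiv1\bmod N$, the fractions $na/c$ and $a/(nc)$ represent the same cusp of $M$. The stabilizers of $a/c$ and $a/(nc)$ in $\Gamma_n$ are generated by $P(a,c)^n$ and $P(a,nc)$ respectively, and we have
$$
a_nP(a,c)^na_n^{-1}=P(na,c),\qquad a_nP(a,nc)a_n^{-1}=P(a,c)^n .
$$
So the periods of $\omega'$ at these two cusps are $\mp(n-1)\res_{\mathfrak a}\omega$. The $2r$ cusps of $\Gamma_n$ obtained in this way are distinct, whence
$$
\sum_{\mathfrak b}|\res_{\mathfrak b}\omega'|\geq2(n-1)\sum_{\mathfrak a}|\res_{\mathfrak a}\omega|.
$$
The component $\omega'_C$ differs from $\pi_2^*\omega_C-\pi_1^*\omega_C$ by $O_n(q(\omega))$. The operator $\pi_{1*}\pi_2^*$ is the Hecke operator of the double coset of $a_n$ on cusp forms of weight two. By the Eichler--Shimura bound its norm is $O(n^{1/2+\varepsilon})$. Therefore
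$$
\|\omega_C'\|^2=\bigl(2n(1+1/\ell)+O(n^{3/4})\bigr)\|\omega_C\|^2+o(q(\omega)).
$$
Dividing by the volume of $\Gamma_n\backslash\HH$, we obtain the following.

\begin{lemma}\label{lem-near}
Let $0<\eta<1$, let $\ell>\ell_0(\Gamma,\eta)$, and let $n>1$ be a power of $\ell$. Then for all $\omega$ in a neighbourhood of $0$, depending on $n$, we have
$$
\Lambda(\delta_n\chi_\omega)\geq(2-\eta)\,q(\omega).
$$
\end{lemma}

\subsection{The exceptional characters}
Let $\mathcal C_\ell$ be the set of $\chi\in\T$ with $\Lambda(\delta_{\ell^2}\chi)=0$, that is, with $\delta_{\ell^2}\chi$ congruence. It is a subgroup of $\T$ containing $\mathcal C$. For large $\ell$ it is discrete by Lemma~\ref{lem-near}, and hence finite.

Suppose that $\chi\in\mathcal C_\ell$ for all large $\ell$. We will show that $\chi\in\mathcal C$. Let $m$ be the order of $\chi$. The restriction of $\delta_{\ell^2}\chi$ to $\Gamma(N)\cap\Gamma_0(\ell^2)$ extends continuously to the closure of this group in $\prod_pSL(2,\Z_p)$, and so it is a product of local characters. For $p\nmid N\ell$ the local character is trivial, since $SL(2,\Z_p)$ is perfect for $p\geq5$. For $p\mid N$ it is trivial on the closed commutator subgroup of the local factor, which is open and does not depend on $\ell$. At $\ell$, the elements $u(b)$ and $\bar u(c)$ of the local factor are commutators with diagonal matrices. The factorization
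$$
\sm abcd=u(b/d)\sm{1/d}00d\bar u(c/d)
$$
then shows that the local character depends only on $d$. So there is a multiple $N_1$ of $4mN$, independent of $\ell$, such that on $\Gamma(N_1)\cap\Gamma_0(\ell^2)$ the value of $\delta_{\ell^2}\chi$ is an $m$-th root of unity depending only on $\ell$ and the entry $d$.

The character $\chi$ is trivial on $u(N_1\Z)$ and $\bar u(N_1\Z)$. Hence its value on $\Gamma(N_1)$ depends only on the bottom row, and we denote it by $[c,d]$. This symbol is defined for coprime $c\equiv0$, $d\equiv1\bmod N_1$, and it satisfies
\begin{align}\label{symb1}
[c,d]=[c+N_1d,d]=[c,d+N_1c],\qquad[c,1]=1 .
\end{align}
Conjugation by $a_{\ell^2}$ changes the bottom row $(\ell^2c,d)$ to $(c,d)$. So for large $\ell\nmid d$ the ratio $[c,d]/[\ell^2c,d]$ is an $m$-th root of unity independent of $c$. Iterating $m$ times we get
\begin{align}\label{symb2}
[\ell^{2m}c,d]=[c,d].
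\end{align}

Now let $(c,d)$ be the bottom row of an element of $\Gamma(N_1^2)$. If $c=0$ then $d=1$ and the symbol is $1$. Otherwise Dirichlet's theorem and \eqref{symb1} allow us to replace $d$ by $-p$, where $p\equiv-1\bmod N_1^2$ is a prime. Since $p\equiv-1\bmod4m$, every square modulo $p$ is a $2m$-th power, and $-1$ is not a square. By Dirichlet's theorem again there is a large $\ell$ with $\ell^{2m}c\equiv\pm N_1\bmod p$. This congruence also holds modulo $N_1$. From \eqref{symb1} and \eqref{symb2} we conclude that
$$
[c,-p]=[\ell^{2m}c,-p]=[\pm N_1,-p]=[\pm N_1,1]=1 .
$$
So $\chi$ is trivial on $\Gamma(N_1^2)$.

\begin{lemma}\label{lem-exc}
If $\chi\notin\mathcal C$, then $\Lambda(\delta_{\ell^2}\chi)>0$ for infinitely many $\ell$.
\end{lemma}

\section{Major and minor arcs}

\subsection{Choice of the primes}
Let $0<\varepsilon<1$ and put $k_0=2\kappa+2$. A prime $\ell$ is split for $(\ell-3)/2$ of the classes $t\bmod\ell$, and these conditions are independent for different primes. So there is a $J=J(\varepsilon,\kappa)$ such that, for any $J$ primes $\ell$, the set of $t$ for which fewer than $k_0$ of them are split has density less than $\varepsilon$. Put $\eta=(\varepsilon/J)^2$, and let $\mathcal P_0$ be a set of $J$ primes exceeding $\ell_0(\Gamma,\eta)$.

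The set $\bigcup_{\ell\in\mathcal P_0}\mathcal C_\ell\smallsetminus\mathcal C$ is finite. Let $\chi_1,\dots,\chi_b$ be its elements. By Lemma~\ref{lem-exc} we can choose finite sets $\mathcal P_1,\dots,\mathcal P_b$, as large as we please, with $\Lambda(\delta_{\ell^2}\chi_j)>0$ for all $\ell\in\mathcal P_j$. Call $t$ \emph{good} if it is simple and each of $\mathcal P_0,\dots,\mathcal P_b$ contains at least $k_0$ primes which are split for $t$. We take the sets so large that the good $t$ have density at least $1-2\varepsilon$. Put
$$
D(\chi)=\max_{0\leq j\leq b}\;\min_{\ell\in\mathcal P_j}\Lambda(\delta_{\ell^2}\chi).
$$
By construction $D(\chi)>0$ for $\chi\notin\mathcal C$. By Lemma~\ref{lem-product} we have
$$
\Lambda(\delta_{\ell^2}\chi)\ll\Lambda(\delta_{\ell^2}(\chi\chi_\omega))+\Lambda(\delta_{\ell^2}\chi_\omega),
$$
and the last term tends to $0$ with $\omega$, by Lemma~\ref{lem-q} for $\Gamma_{\ell^2}$. Hence $D$ is bounded away from zero on compact subsets of $\T\smallsetminus\mathcal C$. Moreover Lemma~\ref{lem-near} gives
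\begin{align}\label{Dnear}
D(\psi\chi_\omega)\geq q(\omega)\qquad\text{for }\psi\in\mathcal C\text{ and small }\omega .
\end{align}

Let $B\geq1$ be a parameter, and let $\mathfrak M$ be the set of the characters $\psi\chi_\omega$ with $\psi\in\mathcal C$ and $q(\omega)\leq B/\log x$. For large $x$ the pieces belonging to different $\psi$ are disjoint. By homogeneity the region $q(\omega)\leq y$ has volume proportional to $y^\kappa$. In particular, for $c>0$,
\begin{align}\label{qtail}
\int_{q(\omega)>B/\log x}x^{-cq(\omega)}\,\dd\omega\ll_c\frac{e^{-cB/2}}{(\log x)^\kappa}.
\end{align}
In what follows a subscript $\varepsilon$ indicates dependence on all the above choices of primes.

\subsection{The minor arcs}
Given $\chi$, let $j$ be an index at which the maximum defining $D(\chi)$ is attained. Every good $t$ lies in $\mathcal T_S$ for some $S\subset\mathcal P_j$ with $|S|=k_0$. For each such $S$ we apply Corollary~\ref{cor-V} with
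$$
E=\Bigl\lfloor\frac{c_0\log x}{2\log Q}\Bigr\rfloor .
$$
Each $n>1$ occurring there is divisible by a prime of $\mathcal P_j$. So $\Lambda(\delta_n\chi)\gg D(\chi)$ by Lemma~\ref{lem-lower}. Using \eqref{H}, and Lemma~\ref{lem-cauchy} with $\psi=1$ and $\rho=0$, we get
$$
\sum_{t\ \mathrm{good}}w(t)|A(t,\chi)|\ll_\varepsilon x^2\Bigl((\log x)^{-\kappa-1}+x^{-c_1D(\chi)}\Bigr)
$$
with an absolute constant $0<c_1<1$. We integrate this over $\T\smallsetminus\mathfrak M$. Near $\mathcal C$ we use \eqref{Dnear} and \eqref{qtail}, and elsewhere the lower bound for $D$.

\begin{lemma}\label{lem-minor}
We have
$$
\sum_{t\ \mathrm{good}}w(t)\int_{\T\smallsetminus\mathfrak M}|A(t,\chi)|\,\dd\chi\ll_\varepsilon\frac{x^2}{(\log x)^\kappa}\Bigl(e^{-c_1B/2}+\frac1{\log x}\Bigr).
$$
\end{lemma}

\subsection{The major arcs}
Now let $q(\omega)\leq B/\log x$, and put $\rho=\rho(\omega)=x^{-2q(\omega)}$. This time we take $S=\{\ell\}$ with $\ell\in\mathcal P_0$, and we keep $E$ fixed as $x\to\infty$. Only finitely many levels $n$ occur. So Corollary~\ref{cor-V}, Lemma~\ref{lem-near} and \eqref{H} give
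$$
\mathcal V(\chi_\omega)\leq\mathcal D\bigl(E^{-1}+\rho^{2-\eta}\bigr)+o(x^2),
$$
while $\mathcal O_1(\chi_\omega)=\rho\mathcal D+o(x^2)$ by Lemma~\ref{lem-off}. Both estimates are uniform in $\omega$. We also have
$$
\rho^{2-\eta}-\rho^2\leq\eta\rho\log(1/\rho)\leq\eta\rho^{1/2}.
$$
Hence Lemma~\ref{lem-cauchy} yields
$$
\sum_{t\in\mathcal T_{\{\ell\}}}w(t)\,|A(t,\psi\chi_\omega)-\rho A(t,\psi)|\ll x^2\bigl(\eta^{1/2}\rho^{1/4}+E^{-1/2}+o(1)\bigr).
$$
We sum over the $J$ primes of $\mathcal P_0$ and integrate over $\omega$, recalling that $J\eta^{1/2}=\varepsilon$.

\begin{lemma}\label{lem-major}
For $\psi\in\mathcal C$ and fixed $B$, $E$ we have
$$
\sum_{t\ \mathrm{good}}w(t)\int_{q(\omega)\leq B/\log x}|A(t,\psi\chi_\omega)-\rho(\omega)A(t,\psi)|\,\dd\omega\ll\frac{x^2}{(\log x)^\kappa}\Bigl(\varepsilon+\frac{JB^\kappa}{\sqrt E}+o(1)\Bigr),
$$
where the implied constant depends only on $\Gamma$.
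\end{lemma}

\section{Conclusion}

\subsection{The local limit theorem}
We split the integral in \eqref{fourier} into $\mathfrak M$ and its complement. On $\mathfrak M$ we replace $A(t,\psi\chi_\omega)$ by $\rho(\omega)A(t,\psi)$, and then extend the integral over $\omega$ to the whole of $H^1(M,\R)$. By \eqref{fourier2} this produces $|\mathcal C|\pi^\star(t,\beta)\Phi_{2\log x}(\beta)$. The three errors are bounded, independently of $\beta$, by Lemma~\ref{lem-minor}, Lemma~\ref{lem-major} and \eqref{qtail}. We choose first $B$ and then $E$ large in terms of $\varepsilon$. For $x/2<t\leq x$ we have
$$
|\Phi_{2\log t}(\beta)-\Phi_{2\log x}(\beta)|\leq\Phi_{2\log t}(0)-\Phi_{2\log x}(0)=o\bigl((\log x)^{-\kappa}\bigr).
$$
Using \eqref{wlow} we conclude that for all large $x$
$$
\sum_{\substack{x/2<t\leq x\\t\ \mathrm{good}}}\;\sup_\beta\Bigl|\pi(t,\beta)-|\mathcal C|\,\pi^\star(t,\beta)\Phi_{2\log t}(\beta)\Bigr|\ll_\Gamma\frac{\varepsilon x^2}{(\log x)^{\kappa+1}}.
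$$
So the supremum is at most $\sqrt\varepsilon\,t/(\log t)^{\kappa+1}$ outside a set of $t$ of upper density $O(\sqrt\varepsilon)$. Since $\varepsilon$ is arbitrary, a diagonal argument gives Theorem~\ref{thm1}.

\subsection{The commutator subgroup of $\Gamma(2)$}\label{sec-comm}
Take for $\Gamma$ the image of $\Gamma(2)$ in $PSL(2,\Z)$. We identify it with the free group generated by $u(2)$ and $\bar u(2)$, which consists of the matrices in $\Gamma(2)$ with diagonal entries $\equiv1\bmod4$. Here $g=0$, $r=3$ and $\vol M=2\pi$. If $\omega$ takes the values $\theta_1$, $\theta_2$ on the two generators, then
$$
q(\omega)=|\theta_1|+|\theta_2|+|\theta_1-\theta_2| .
$$
The hexagon $q\leq1$ has area $3/4$, so that $\Phi_L(0)=3/(2L^2)$.

Let $\Gamma^\star$ be the congruence closure of $\Gamma(2)'$. It is the common kernel of the characters in $\mathcal C$. By \cite[\S3]{Og}, it contains $\Gamma(48)$, is contained in $\Gamma(4)$, and has $4\cdot8$ elements modulo $48$. The group $\Gamma$ has $256\cdot24$ elements modulo $48$. Hence $|\mathcal C|=192$. Traces in $\Gamma(4)$ are $\equiv2\bmod16$, so an admissible $t$ is determined by $|t|$. If $|t|$ is simple, each $SL(2,\Z)$-class of trace $t$ in $\Gamma^\star$ splits into six classes of $\Gamma$. So Theorem~\ref{thm1} with $\beta=0$ shows that, outside a set of density zero,
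\begin{align}\label{almost}
h'(t)=\frac{72\,h^\star(t)}{(\log|t|)^2}+o\left(\frac{|t|}{(\log|t|)^3}\right).
\end{align}

It remains to bound $h^\star(t)$ from below. Let $t$ be admissible, with $|t|>2$. By compactness there is an element $\hat\gamma$ of trace $t$ in the closure of $\Gamma^\star$ in $SL(2,\Z_2\times\Z_3)$. Let $f=2^a3^b$ be maximal such that $\hat\gamma$ is scalar modulo $f$. Then $d=(t^2-4)/f^2$ is a discriminant. Each class of primitive forms $(A_1,A_2,A_3)$ of discriminant $d$ gives a different conjugacy class of matrices
$$
\begin{pmatrix}(t-A_2f)/2&-A_3f\\A_1f&(t+A_2f)/2\end{pmatrix}\in SL(2,\Z).
$$
A non-scalar element of $SL(2,\Z_p)$ is determined up to $GL(2,\Z_p)$-conjugacy by its trace and the largest power of $p$ modulo which it is scalar. So these matrices are conjugate to $\hat\gamma$ in $GL(2,\Z_2\times\Z_3)$. The closure of $\Gamma^\star$ is normal in this group, being the closed commutator subgroup of a normal subgroup. Hence the matrices lie in $\Gamma^\star$, and Dirichlet's class number formula gives
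$$
h^\star(t)\geq\frac{\sqrt{t^2-4}}{f\log|t|}\,L(1,\chi_d).
$$
Since $f^2\mid t^2-4$, we have $f\ll_\varepsilon1$ outside a set of $t$ of upper density $\varepsilon$.

For the $L$-value we use \cite[Proposition 2.2]{GS}. It implies that for all but $O(X^{1/5})$ primitive characters $\chi$ of conductor at most $X$ one has
$$
L(1,\chi)\sim\prod_{p\leq(\log X)^{20}}\bigl(1-\chi(p)/p\bigr)^{-1}.
$$
We take $X=x^2$. A given real quadratic field arises as $\mathbb Q(\sqrt{t^2-4})$ for only $O(\log x)$ values $|t|\leq x$. So for all but $o(x)$ of these values
$$
\log L(1,\chi_d)\geq-\Bigl|\sum_{2<p\leq(\log X)^{20}}\frac1p\Bigl(\frac{t^2-4}{p}\Bigr)\Bigr|-2\sum_{p\mid t^2-4}\frac1p-O(1).
$$
The second sum has bounded mean over $2<|t|\leq x$. The first has bounded mean square, because $\sum_{t\bmod p}\bigl(\frac{t^2-4}{p}\bigr)=-1$. It follows that $h^\star(t)\gg_\varepsilon|t|/\log|t|$ for all admissible $t$ outside a set of upper density $O(\varepsilon)$. Combining this with \eqref{almost} and letting $\varepsilon\to0$, we obtain Theorem~\ref{thm2}.

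\end{document}
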